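\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand\ZZ{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\A{\mathbb A}
\newcommand\cB{\mathfrak B}
\newcommand\cP{\mathcal P}
\newcommand\cE{\mathcal E}
\newcommand\LLL{L\log\log L}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}
\title{The optimal Orlicz class in the ergodic theorems for free groups and Lorentz groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much integrability is needed for pointwise convergence of even spherical averages in probability preserving actions of free groups, and of ball averages in actions of $SO^0(n,1)$. Convergence was known to hold in $L\log L$ and to fail in $L^1$. We show that it holds in an Orlicz class if and only if the class is contained in $\LLL$. The positive half follows from a maximal inequality for all non-elementary hyperbolic groups, which we prove by covering arguments on horospheres.
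\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Basic definitions}

Suppose a locally compact group $G$ has a pmp (probability-measure-preserving) action on a standard space $(X,m)$. A finite measure $\zeta$ on $G$ then acts on functions by
$$\zeta f(x)=\int f(g^{-1}x)\,d\zeta(g).$$
An \emph{Orlicz function} is a convex, strictly increasing $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$. The class $\Phi(L)$ consists of the functions with $\int\Phi(|f|)\,dm<\infty$. For $\Phi_0(t)=t\log\log(e^e+t)$ it is denoted by $\LLL$. For a family $\{\zeta_r\}_{r\ge1}$ of probability measures we use the following terms:
\begin{itemize}
\item it is \emph{pointwise convergent in $\Phi(L)$} if $\zeta_rf$ converges a.e.\ as $r\to\infty$, for all pmp actions and all $f\in\Phi(L)$;
\item it is \emph{pointwise ergodic in $\Phi(L)$} if moreover the limit is the conditional expectation of $f$ on the $G$-invariant sets;
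\item it \emph{diverges in $\Phi(L)$} if in some ergodic pmp action there is $0\le f\in\Phi(L)$ with $\sup_r\zeta_rf=\infty$ a.e.;
\item it satisfies the \emph{weak $\LLL$ maximal inequality} if there is $C$ such that, for all pmp actions, all $f$ and all $\lambda>0$,
$$m\Big\{\sup_r\zeta_r|f|>\lambda\Big\}\le C\int\Phi_0(|f|/\lambda)\,dm .$$
\end{itemize}

In this paper a \emph{hyperbolic group} $(\Gamma,d)$ is a non-elementary group with a proper, left-invariant, Gromov hyperbolic metric in which, for some fixed $c$, any two points are joined by a $(1,c)$-quasi-geodesic. Word metrics on non-elementary word hyperbolic groups are examples. We write $|\gamma|=d(e,\gamma)$, and $\beta_r$ for the uniform probability measure on $\{|\gamma|\le r\}$. For a word metric, $\sigma_n$ is the uniform probability measure on $\{|\gamma|=n\}$. For a simple Lie group $G$, $\beta_r$ is normalized Haar measure on the preimage of the ball of radius $r$ about the base point of $G/K$. A group is \emph{large} if a subgroup of finite index maps onto the free group $\FF_2$.

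\subsection{Statement of main results}

The first two theorems show that convergence is governed by the condition
\begin{equation}\label{eqn:cond}
\liminf_{t\to\infty}\frac{\Phi(t)}{t\log\log t}>0 .
\end{equation}

\begin{thm}\label{thm:free}
Let $\FF$ be a free group of finite rank at least $2$, with the word metric of a free basis. Then $\{\sigma_{2n}\}$ is pointwise convergent in $\Phi(L)$ if and only if \eqref{eqn:cond} holds.
\end{thm}

\begin{thm}\label{thm:Lie}
Let $G$ be a connected simple Lie group of real rank one with finite center. Then $\{\beta_r\}$ is pointwise ergodic in $\LLL$. If $G=SO^0(n,1)$, $n\ge2$, then $\{\beta_r\}$ is pointwise ergodic in $\Phi(L)$ if and only if \eqref{eqn:cond} holds.
\end{thm}

Both are deduced from results on hyperbolic groups. The upper bound needs no further hypothesis.

\begin{thm}\label{thm:max}
On every hyperbolic group $(\Gamma,d)$, the family $\{\beta_r\}$ satisfies the weak $\LLL$ maximal inequality.
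\end{thm}

\begin{thm}\label{thm:div}
Let $(\Gamma,d)$ be a large hyperbolic group, where $d$ is a word metric or an orbit metric of a proper cocompact isometric action on a $CAT(-1)$ space. If \eqref{eqn:cond} fails, then $\{\beta_r\}$ diverges in $\Phi(L)$.
\end{thm}

\subsection{Comments on the endpoint problem}

Let us compare these statements with earlier work.
\begin{enumerate}
\item {\bf Free groups}. Nevo and Stein \cite{NS94} proved that $\{\sigma_{2n}\}$ is pointwise convergent in $L^p$, $p>1$, and asked about $L^1$. Bufetov \cite{Bu02} reached $L\log L$ using Rota's theorem \cite{Ro62}. Tao \cite{Ta15} showed that convergence fails in $L^1$, adapting an example of Ornstein \cite{Or68}. As far as we know, the problem was undecided in $L(\log L)^\alpha$ for every $0<\alpha<1$.
\item {\bf Lie groups}. Ball averages on semisimple groups are pointwise ergodic in $L^p$, $p>1$ \cite{NS97,MNS00}. In rank one, Bowen and Nevo \cite{BN19} gave a geometric proof which reaches $L\log L$. Bowen and Burton \cite{BB20} showed failure in $L^1$ for $PSL_2(\mathbb R)$.
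\item {\bf Hyperbolic groups}. Bowen and Nevo \cite{BN15} proved that the ball maximal function maps $L\log L$ to $L^1$. Theorem \ref{thm:max} is of weak type, which is what convergence requires. For instance, it extends the theorem of Bufetov, Klimenko and Series on Fuchsian groups \cite{BKS23} from $L\log L$ to $\LLL$.
\end{enumerate}
We do not determine the optimal class for hyperbolic groups that are not large, or for rank-one groups other than $SO^0(n,1)$.

\subsection{A brief sketch}

The starting point is the method of \cite{BN15}. For a boundary point $\xi$ with horofunction $h_\xi$, Bowen and Nevo intersect the sets $\{\gamma:|\gamma|-h_\xi(\gamma)\le r\}$ with a horospherical shell. The resulting family is regular, so Wiener's covering argument gives a weak $(1,1)$ inequality, as it would for an amenable group. Integrating over $\xi$ recovers the spherical shells of $\Gamma$. A logarithm is lost in this last step, since weak $L^1$ bounds cannot be integrated.

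We use the same sets and the same integration, but draw from the covering argument two estimates that can be integrated. One is a maximum principle. The other is an upcrossing inequality, in the spirit of the covering proofs of Kalikow and Weiss \cite{KW99}.

They are applied on $X\times\ZZ$, where the second coordinate is the radius. We first show that if $0\le f\le2^{M/2}$, then the shell average of radius $n$ is dominated, up to a small error, by its mean over radii within $n/M$ of $n$. Next we let the radius be a function $\tau(x)$. By the maximum principle, it is enough to bound how often a geodesic, with the radius increasing along it, returns to the graph of $\tau$. Only about $\log M$ dyadic scales matter, and we show that on average each contributes a bounded amount. Since $\log M$ is comparable to $\log\log2^{M/2}$, this gives Theorem \ref{thm:max}. The count is analogous to C\'ordoba's for the Kakeya maximal function \cite{Cor77}. A count of dyadic frequencies in time also produces the logarithm in the bound of Spector and Stockdale \cite{SS26} for the Euclidean heat maximal operator. Their Fourier methods rely on a semigroup, which is not available here.

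For Theorem \ref{thm:div} we use the time delays of \cite{Or68,Ta15,BB20}. We replace the inductive constructions of those papers by an explicit one whose size can be controlled.

{\bf Organization of the paper}. The geometry is set up in \S\ref{sec:geom}, and the two covering estimates are proved in \S\ref{sec:cover}. Theorem \ref{thm:max} is proved in \S\ref{sec:max} and Theorem \ref{thm:div} in \S\ref{sec:div}, which ends with the proofs of Theorems \ref{thm:free} and \ref{thm:Lie}.

{\bf Convention}. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$. These constants, and those in $O(1)$, may change from line to line. Unless we say otherwise they depend only on $(\Gamma,d)$, and in \S\ref{sec:div} also on the groups and homomorphism fixed there.

\section{Hyperbolic groups and horospheres}\label{sec:geom}

Throughout, $(\Gamma,d)$ is a hyperbolic group and $(p|q)_z$ is the Gromov product.

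\subsection{Horofunctions and the boundary measure}

For $\xi\in\partial\Gamma$ put $h_\xi(\gamma)=\inf\liminf_i\big(d(\gamma,z_i)-|z_i|\big)$, with the infimum over sequences $z_i\to\xi$. This function is $1$-Lipschitz and vanishes at $e$. Every sequence $z_i\to\xi$ computes it up to $O(1)$, so
\begin{equation}\label{eqn:cocycle}
h_{\gamma\xi}(\gamma q)=h_\xi(q)-h_\xi(\gamma^{-1})+O(1).
\end{equation}
We need the following facts from Patterson--Sullivan theory (\cite{Co93}, \cite[Theorem 2.3]{BHM11}; see also \cite[\S\S3--4]{BN15}). There are $v>0$ and an ergodic quasi-invariant probability measure $\nu$ on $\partial\Gamma$ such that, for all $\gamma\in\Gamma$, $r\ge0$ and Borel $Y\subset\partial\Gamma$,
\begin{gather}
|B(\gamma,r)|\asymp e^{vr},\qquad \nu\{\xi:|\gamma|-h_\xi(\gamma)>2r\}\lesssim e^{-vr},\label{eqn:growth}\\
\nu(\gamma Y)\asymp\int_Ye^{-vh_\eta(\gamma^{-1})}\,d\nu(\eta).\label{eqn:qc}
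\end{gather}

\subsection{Volume growth and regularity}

Fix $\xi\in\partial\Gamma$ and $N\in\ZZ$. Define the \emph{height} $b(\gamma)=N-h_\xi(\gamma)$, and
$$[p,q]=\tfrac12\big(b(p)+b(q)+d(p,q)\big)\ \ge\ \max\{b(p),b(q)\}.$$
This is roughly the height at which the rays from $p$ and $q$ to $\xi$ merge. Hyperbolicity with base point $z_i\to\xi$ gives a constant $\delta$ such that
\begin{equation}\label{eqn:ultra}
[p,q]\le\max\{[p,\gamma],[\gamma,q]\}+\delta .
\end{equation}
For $r\ge b(p)$ and $c\ge0$ put
$$\cB(p,r)=\{\gamma:[p,\gamma]\le r\},\qquad \cB_c(p)=\cB(p,b(p)+c).$$
We call $\cB(p,r)$ a \emph{cone} of \emph{size} $e^{vr}$. The averaging sets of \cite{BN15} are essentially the intersections of the cones $\cB_c(e)$ with a horospherical shell. Note that
\begin{equation}\label{eqn:below}
0\le d(p,\gamma)-\big(b(p)-b(\gamma)\big)\le2c\qquad\text{for }\gamma\in\cB_c(p).
\end{equation}
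By \eqref{eqn:ultra}, two points of $\cB(p,r)$ of height $r+O(1)$ are at distance $O(1)$.

For every $p$ and $s\ge0$ there is an \emph{ancestor} $p^{(s)}$, that is, a point with $d(p,p^{(s)})=s+O(1)$ and $b(p^{(s)})=b(p)+s+O(1)$. Indeed, by properness some point occurs at time $s$ on quasi-geodesics from $p$ to infinitely many $z_i$. It satisfies $[p,p^{(s)}]=b(p)+s+O(1)$.

The next lemma is the form in which we use the regularity found in \cite{BN15}.

\begin{lem}\label{lem:reg}
There is a constant $a_0$ for which the following hold.
\begin{enumerate}
\item For each $\gamma$, $\nu\{\xi:\gamma\in\cB_{a_0}(e)\}\ge1/2$.
\item The number of points of $\cB(p,r)$ of height at least $t$ is $\lesssim e^{v(r-t)}$.
\item A finite family of cones has a disjoint subfamily $\cB(p_i,r_i)$ such that the cones $\cB(p_i,r_i+2\delta)$ cover its union.
\item If $p_i\in\cB(p,r)$ and the cones $\cB_{a_0}(p_i)$ are disjoint, then $\sum_ie^{vb(p_i)}\lesssim e^{vr}$.
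\end{enumerate}
\end{lem}

\begin{proof}
Item (1) follows from \eqref{eqn:growth} when $a_0$ is large. For (2), let $q=p^{(r-b(p))}$. If $\gamma\in\cB(p,r)$ then $[q,\gamma]\le r+O(1)$, so $d(q,\gamma)\le r-b(\gamma)+O(1)$. Now use \eqref{eqn:growth}. For (3), select cones greedily in order of decreasing size and apply \eqref{eqn:ultra} twice.

For (4), we may assume the family is finite. Take $t\le\min_ib(p_i)$ and $n_i=b(p_i)-t$. All points of $B(p_i,n_i)$ have height at least $t$. Let $\gamma$ be such a point outside $\cB_{a_0}(p_i)$, and let $q=p_i^{(a_0)}$. Then $[q,\gamma]\le[p_i,\gamma]+O(1)$, so $d(q,\gamma)\le n_i-a_0+O(1)$, with $O(1)$ independent of $a_0$. Thus for large $a_0$ at least half of $B(p_i,n_i)$ lies in $\cB_{a_0}(p_i)$. These cones are disjoint subsets of $\cB(p,r+a_0+\delta)$, so (2) gives $\sum_ie^{vn_i}\lesssim e^{v(r-t)}$.
\end{proof}

\subsection{Radial kernels}

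By \eqref{eqn:growth} we can fix an integer $a\ge1$ such that $\Sigma_n=\{n\le|\gamma|<n+a\}$ has $\asymp e^{vn}$ elements for every integer $n\ge0$. Let $\phi(s)=(1+|s|)^{-2}$. Then
\begin{equation}\label{eqn:phi}
\phi(s+s')\le(1+|s'|)^2\phi(s),\qquad\sum_{j\in\ZZ}\phi(s-j)\phi(s'+j)\lesssim\phi(s+s').
\end{equation}
Define
$$S_n(\gamma)=e^{-v|\gamma|}1_{\Sigma_n}(\gamma),\qquad R_n=\sum_{j\ge0}\phi(n-j)S_j .$$
These are symmetric measures of mass $\asymp1$, so they act as self-adjoint operators. We have $S_n\le R_n$ and $R_n(\gamma)\asymp e^{-v|\gamma|}\phi(n-|\gamma|)$. Products of measures are convolutions.

\begin{lem}\label{lem:conv}
$R_iR_j\lesssim R_{i+j}$ for all $i,j\ge0$.
\end{lem}

\begin{proof}
Fix $\gamma$. For $q\in\Gamma$ let $k$ and $l$ be the integer parts of $(q|\gamma)_e$ and $(e|\gamma)_q$. Then $|q|=k+l+O(1)$ and $d(q,\gamma)=|\gamma|-k+l+O(1)$. By hyperbolicity, $q$ lies within $l+O(1)$ of the point at time $k$ on a quasi-geodesic from $e$ to $\gamma$. So each pair $(k,l)$ arises from $\lesssim e^{vl}$ points $q$, and
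$$R_iR_j(\gamma)\lesssim e^{-v|\gamma|}\sum_{k,l\ge0}e^{-vl}\phi(i-k-l)\,\phi(j-|\gamma|+k-l).$$
Sum over $k$ and then over $l$, using \eqref{eqn:phi}.
\end{proof}

For $\gamma\in\Sigma_n$ choose points $\gamma_0,\dots,\gamma_n$ on a quasi-geodesic from $e$ to $\gamma$, with $|\gamma_i|=i+O(1)$. Let $r\ge1$ and $0\le n_1\le\dots\le n_r\le n$. In any action, for nonnegative functions $f,F_1,\dots,F_r$,
\begin{equation}\label{eqn:path}
\sum_\gamma S_n(\gamma)f(\gamma^{-1}x)\prod_{l=1}^rF_l(\gamma_{n_l}^{-1}x)\le C^r\big(R_{n_1}F_1R_{n_2-n_1}F_2\cdots F_rR_{n-n_r}f\big)(x),
\end{equation}
where $F_l$ acts by multiplication. Indeed, $\gamma$ is determined by its increments $\gamma_{n_1}$, $\gamma_{n_1}^{-1}\gamma_{n_2},\dots,\gamma_{n_r}^{-1}\gamma$, whose lengths are $n_1,n_2-n_1,\dots,n-n_r$ up to $O(1)$.

\section{Covering arguments on horospheres}\label{sec:cover}

In this section and the next we fix a pmp action of $\Gamma$ on $(X,m)$. For a function $U$ on $X\times\ZZ$ we write $U_t=U(\cdot,t)$.

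\subsection{A maximum principle}

Let $U\ge0$ be bounded, with $U_t=0$ for all but finitely many $t$. Its \emph{potential} is
$$\cP U(x,t)=\sum_{j\ge0}S_jU_{t+j}(x).$$

\begin{prop}\label{prop:principle}
There is a constant $a_1$ with the following property. If $\cP U(x,t')\le A$ whenever $U(x,t)>0$ and $|t'-t|\le a_1$, then $\cP U\lesssim A$ everywhere.
\end{prop}

\begin{proof}
Fix $(x,t)$ and take $N=0$. For $\xi\in\partial\Gamma$, consider the finitely many pairs $(\gamma,j)$ with $\gamma\in\cB_{a_0}(e)$ for which the term $S_j(\gamma)U(\gamma^{-1}x,t+j)$ is positive. It suffices to show that these terms add up to $\lesssim A$, since we can then integrate over $\xi$ using Lemma \ref{lem:reg}(1).

Apply Lemma \ref{lem:reg}(3),(4) to the cones $\cB_{a_0}(\gamma)$. We obtain pairs $(p_i,j_i)$ from our list with $\sum_ie^{vb(p_i)}\lesssim1$, such that every listed $\gamma$ lies in some $\cB_{a_0+2\delta}(p_i)$. By \eqref{eqn:below}, each listed pair has $j=-b(\gamma)+O(1)$. If also $\gamma\in\cB_{a_0+2\delta}(p_i)$, then $|p_i^{-1}\gamma|=j-j_i+O(1)$. Hence, for a suitable constant $a_1$, the terms with $\gamma$ in this cone add up to
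$$\lesssim e^{vb(p_i)}\sum_{|t'-t-j_i|\le a_1}\cP U(p_i^{-1}x,t')\lesssim e^{vb(p_i)}A,$$
because $U(p_i^{-1}x,t+j_i)>0$. Now sum over $i$.
\end{proof}

\subsection{An upcrossing inequality}

For bounded $f\ge0$, $s>0$ and integers $0\le t\le t'$, put
$$\Delta_s^f(t,t')=\ip{1_{\{R_{t'}f\le s/K_0\}}}{S_{t'-t}1_{\{R_tf>s\}}},$$
where $K_0\ge1$ is the constant of the next proposition.

\begin{prop}\label{prop:cross}
If the constant $K_0$ is large enough, then for all integers $0\le t_1\le t_1'<t_2\le t_2'<\cdots$,
$$\sum_k\Delta^f_s(t_k,t_k')\lesssim\|f\|_1/s .$$
\end{prop}

The proof uses a local form of the horospherical weak $(1,1)$ inequality. Fix $x,\xi,N$ and set
$$u(p)=\sum_\gamma e^{-vd(p,\gamma)}\phi\big(b(p)-d(p,\gamma)\big)f(\gamma^{-1}x).$$
Thus $u(p)\asymp R_tf(p^{-1}x)$ when $b(p)=t+O(1)$.

\begin{lem}\label{lem:weak}
Any finite set of points $q\in\cB_c(p)$ with $u(q)>s$ can be covered by cones of total size $\lesssim e^{vb(p)}u(p)/s$. The constant may depend on $c$.
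\end{lem}

\begin{proof}
Let $\mu(\gamma)=e^{vb(\gamma)}\phi(b(\gamma))f(\gamma^{-1}x)$ for $\gamma\in\cB_{c+\delta}(p)$, and let $\mu$ vanish elsewhere. For $\gamma$ in this cone put $j=[q,\gamma]-b(q)\ge0$. By \eqref{eqn:phi}, the $\gamma$-term of $u(q)$ equals $e^{-vb(q)-2vj}\mu(\gamma)$ up to a factor between $(1+2j)^{-2}$ and $(1+2j)^2$. Taking $q=p$ gives $\mu(\Gamma)\lesssim e^{vb(p)}u(p)$.

Now let $q\in\cB_c(p)$ and $l=b(p)-b(q)\ge-c$. If $\gamma\notin\cB_{c+\delta}(p)$, then $|[q,\gamma]-[p,\gamma]|\le\delta$ by \eqref{eqn:ultra}, so $d(q,\gamma)=d(p,\gamma)+l+O(1)$. These $\gamma$ contribute $\lesssim e^{-vl}(1+|l|)^2u(p)\lesssim u(p)$ to $u(q)$. Therefore
$$u(q)\lesssim u(p)+\sum_{j\ge1}j^2e^{-vb(q)-2vj}\mu(\cB_j(q))\lesssim u(p)+\sup_{r\ge b(q)}e^{-vr}\mu(\cB(q,r)).$$
So there are two cases. Either $u(p)\gtrsim s$, and the single cone $\cB_c(p)$ suffices. Or each of our points $q$ has a cone with $\mu(\cB(q,r))\gtrsim se^{vr}$. In that case Lemma \ref{lem:reg}(3) gives a cover of total size $\lesssim\mu(\Gamma)/s$.
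\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cross}]
We may assume there are finitely many $k$. Take $N\ge\max_kt_k'$ and fix $x,\xi$. Let $c\ge a_0$ be a constant, specified below independently of $K_0$. Call $(p,q)$ a \emph{$k$-pair} if
\begin{gather}
|b(p)-t_k'|\le c,\qquad q\in\cB_c(p),\qquad p^{-1}q\in\Sigma_{t_k'-t_k},\label{eqn:pair}\\
R_{t_k'}f(p^{-1}x)\le s/K_0,\qquad R_{t_k}f(q^{-1}x)>s.\notag
\end{gather}
For such a pair, $b(q)=t_k+O(1)$, $u(p)\lesssim s/K_0$ and $u(q)\gtrsim s$. Given $k$ and $q$ there are $O(1)$ choices of $p$. Define a measure $\theta$ on $\Gamma$ by placing mass $e^{vt_k}$ at $q$ for each $k$ and each $k$-pair $(p,q)$. Let $\Theta$ be the supremum of $e^{-vr}\theta(\cB(p_0,r))$ over all cones.

\medskip\noindent{\bf Claim}. $\Theta\lesssim1$ if $K_0$ is large.

\noindent{\em Proof of Claim.} By Lemma \ref{lem:reg}(2), each $k$ contributes $\lesssim e^{vr}$ to $\theta(\cB(p_0,r))$. In particular $\Theta<\infty$. Only indices with $t_k\le r+O(1)$ contribute, and $O(1)$ of these have $t_k'>r$.

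Consider the finitely many $k$-pairs with $t_k'\le r$ and $q\in\cB(p_0,r)$. They have $p\in\cB(p_0,r+O(1))$. Apply Lemma \ref{lem:reg}(3),(4) to the cones $\cB_c(p)$. This selects points $p_i$ with $\sum_ie^{vb(p_i)}\lesssim e^{vr}$ such that the cones $\cB_{c+2\delta}(p_i)$ contain all the points $q$. By Lemma \ref{lem:weak}, these points are covered by cones of total size $\lesssim e^{vr}/K_0$. Hence $\Theta\le C+C\Theta/K_0$, which proves the claim.

\medskip
If a $k$-pair has $p\in\cB_c(e)$, then $q\in\cB_{2c+\delta}(e)$. So the claim and Lemma \ref{lem:weak}, applied at $e$, give
\begin{equation}\label{eqn:count}
\sum_ke^{vt_k}\,\#\{k\text{-pairs with }p\in\cB_c(e)\}\lesssim e^{vN}R_Nf(x)/s .
\end{equation}

It remains to integrate over the boundary. Fix $k$ and $\gamma\in\Sigma_{t_k'-t_k}$, and let $n=N-t_k'$. The set $\{\eta:|\gamma|-h_\eta(\gamma)\le2a_0\}$ has measure at least $1/2$. By the existence of ancestors, it can be partitioned into Borel sets $Y_p$ with $|p|=n+O(1)$ and $h_\eta(p^{-1})=-n+O(1)$ on $Y_p$. For $\xi\in pY_p$, \eqref{eqn:cocycle} gives
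$$h_\xi(p)=n+O(1),\qquad h_\xi(p\gamma)=n+|\gamma|+O(1).$$
We choose $c$ so that this implies $p\in\cB_c(e)$ and \eqref{eqn:pair} for $q=p\gamma$. By \eqref{eqn:qc}, $\sum_p\nu(pY_p)\gtrsim e^{vn}$. Also $e^{vt_k}e^{vn}\asymp e^{vN}S_{t_k'-t_k}(\gamma)$, and $m$ is invariant. So the integral of the left side of \eqref{eqn:count} against $\nu\times m$ is $\gtrsim e^{vN}\sum_k\Delta^f_s(t_k,t_k')$. The integral of the right side is $\lesssim e^{vN}\|f\|_1/s$.
\end{proof}

\section{The maximal inequality}\label{sec:max}

\subsection{Reduction to two propositions}

Let $M=2^J$, where $J\ge2$ is an integer. Put $w(n)=1+n/M$ and
$$\A_n^Mf=\frac1{w(n)}\sum_{t\ge0,\ |t-n|\le w(n)}R_tf .$$
Theorem \ref{thm:max} rests on the next two statements, whose constants do not depend on $M$.

\begin{prop}\label{prop:smooth}
For bounded $f\ge0$ there is a function $\cE\ge0$ such that
$$S_nf\le C\A_n^Mf+\cE\quad\text{for all }n\ge0,\qquad\|\cE\|_2^2\lesssim2^{-M}\|f\|_\infty\|f\|_1 .$$
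\end{prop}

\begin{prop}\label{prop:linear}
Let $J$ exceed a suitable constant. Let $E\subset X$ be measurable, and let $\tau:E\to\ZZ_{\ge0}$ be bounded and measurable. Then there is $F\subset E$ with $m(F)\lesssim J^{-1/4}m(E)$ such that, for all $f\ge0$,
$$\int_{E\setminus F}\A^M_{\tau(x)}f(x)\,dm(x)\lesssim J\|f\|_1 .$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:max} given Propositions \ref{prop:smooth}, \ref{prop:linear}]
Let $f\ge0$. By \eqref{eqn:growth}, $\beta_rf\lesssim\sup_nS_nf$. Also $\Phi_0(2t)\lesssim\Phi_0(t)$. So after rescaling it suffices to show that $E=\{\max_{n\le N}S_nf>1\}$ has measure $\lesssim\int\Phi_0(f)\,dm$, uniformly in $N$. For $x\in E$ let $\tau(x)$ be the least $n$ with $S_nf(x)>1$.

Put $J_j=2^j$, $M_j=2^{J_j}$ and $H_j=2^{M_j/2}$. Let $F_j$ be the set given by Proposition \ref{prop:linear} for $J_j$. For a large constant $j_0$, the set $E'=E\setminus\bigcup_{j\ge j_0}F_j$ has measure at least $m(E)/2$. Write $f=\sum_{j\ge j_0}f_j$, where $f_{j_0}=f1_{\{f\le H_{j_0}\}}$ and $f_j=f1_{\{H_{j-1}<f\le H_j\}}$ for $j>j_0$. By Proposition \ref{prop:smooth}, on $E'$,
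$$1<C\sum_j\A^{M_j}_\tau f_j+\sum_j\cE_j,\qquad\text{where }\|\cE_j\|_2^2\lesssim2^{-M_j/2}\|f\|_1 .$$
One of the two terms exceeds $1/2$. We estimate the first in $L^1(E')$ and the second in $L^2$, and get
$$m(E')\lesssim\sum_jJ_j\|f_j\|_1+\|f\|_1 .$$
Finally, $J_j\lesssim\log\log(e^e+f)$ wherever $f_j\ne0$.
\end{proof}

\subsection{Separating the radius from the position}

Give $X\times\ZZ$ the product of $m$ and counting measure. For an integer $D\ge1$ and $U\ge0$, define $\overline U=\sum_tU_t$ and
$$(TU)_t=\frac1D\sum_{0\le i<D}R_iU_{t+i},\qquad(A_DU)_t=\frac1D\sum_{|i|\le D}U_{t+i},\qquad W_D=\frac1D\sum_{0\le i<D}R_i .$$
The adjoint $T^*$ is given by the formula for $T$ with $t-i$ in place of $t+i$.

\begin{lem}\label{lem:TT}
For $U\ge0$ the following hold, with constants independent of $D$.
\begin{enumerate}
\item $\|TU\|_2^2+\|T^*U\|_2^2\lesssim D^{-1}\ip{\overline U}{W_{2D}\overline U}$.
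\item $\|\sup_t(T^*U)_t\|_{L^2(X)}\lesssim D^{-1/2}\|U\|_2$.
\item If $V\ge0$ is bounded, $K\ge1$ and $Z\subset\{V>KA_DV\}$, then
$$\|T(1_ZU)\|_2+\|T^*(1_ZU)\|_2\lesssim K^{-1/2}\|U\|_2 .$$
\end{enumerate}
\end{lem}

\begin{proof}
We have $(T^*TU)_t=D^{-2}\sum_{i,j}R_iR_jU_{t+j-i}$, and $(i,j)$ is determined by $(i+j,j-i)$. The same applies to $TT^*$. So Lemma \ref{lem:conv} gives
\begin{equation}\label{eqn:TT}
T^*TU+TT^*U\lesssim W_{2D}A_DU .
\end{equation}
Since $A_DU\le\overline U/D$, (1) follows.

For (2), let $g\ge0$, let $\tau:X\to\ZZ$ be measurable, and put $U'(x,t)=g(x)1_{\{t=\tau(x)\}}$. By (1),
$$\int g(x)\,T^*U(x,\tau(x))\,dm=\ip{TU'}{U}\lesssim D^{-1/2}\|g\|_2\|U\|_2 .$$

For (3), partition $\ZZ$ into intervals $I$ of $D$ integers, and put $U_I=\sum_{t\in I}(1_ZU)_t$. If $t\in I$ and $(x,t)\in Z$, then $V(x,t)>KD^{-1}\sum_{t'\in I}V(x,t')$. For each $x$ this happens for at most $D/K$ values of $t\in I$. Hence $\sum_I\|U_I\|_2^2\le(D/K)\|U\|_2^2$. By \eqref{eqn:TT}, the squares of both norms in (3) are $\lesssim D^{-1}\sum\ip{U_I}{W_{2D}U_{I'}}$, where $I,I'$ run over equal or adjacent intervals. This is $\lesssim D^{-1}\sum_I\|U_I\|_2^2$.
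\end{proof}

\subsection{Smoothing in the radius}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
If $n<2M$ then $S_nf\le3\A_n^Mf$. So consider $k$ with $2^k\ge2M$, and let $D=2^{k-1}/M$. Put $u_t=R_tf$ for $t\ge0$ and $u_t=0$ for $t<0$. For a constant $K\ge8K_0^2$ to be chosen, let
$$Z_k=\{(x,t):2^{k-1}\le t<2^{k+1},\ u(x,t)>KA_Du(x,t)\},\qquad\epsilon_k=\max_t\|(1_{Z_k}u)_t\|_2^2 .$$

\noindent{\bf Claim 1}. $\sum_k\epsilon_k\lesssim\|f\|_\infty\|f\|_1$.

\noindent{\em Proof of Claim 1.} Let $Y_{k,t,s}=\{x:(x,t)\in Z_k,\ s<u_t(x)\le2s\}$. For $x$ in this set, $\sum_{|i|\le D}u_{t+i}(x)<2sD/K$. So at least $D/4$ integers $i\in[0,D/2]$ satisfy $u_{t+2i}(x)\le s/K_0^2$. For such $i$, divide the elements $\gamma\in\Sigma_i$ according to whether or not $u_{t+i}(\gamma^{-1}x)\le s/K_0$. Since $S_i$ is symmetric and has mass $\gtrsim1$, this gives
$$m(Y_{k,t,s})\lesssim\max_{0\le i\le D/2}\Big(\Delta^f_s(t,t+i)+\Delta^f_{s/K_0}(t+i,t+2i)\Big).$$
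All radii here lie in $[2^{k-1},2^{k+2})$. Applying Proposition \ref{prop:cross} to each class of $k$ modulo $3$, we get $\sum_k\max_tm(Y_{k,t,s})\lesssim\|f\|_1/s$. Multiply by $4s^2$ and sum over $s\in2^{\ZZ}$ with $s\lesssim\|f\|_\infty$. This proves the claim.

\medskip\noindent{\bf Claim 2}. If $K$ is large, there is $\cE_k\ge0$ with $\|\cE_k\|_2^2\le2^{-M}\epsilon_k$ and $S_nf\le CK\A_n^Mf+\cE_k$ for $2^k\le n<2^{k+1}$.

\noindent{\em Proof of Claim 2.} Choose $i_1,\dots,i_M$ independently and uniformly in $\{0,\dots,D-1\}$, and let $n_l=i_1+\dots+i_l<2^{k-1}$. For $\gamma\in\Sigma_n$ put $\chi_l=1_{Z_k}(\gamma_{n_l}^{-1}x,n-n_l)$. Then
$$1\le\frac2M\sum_{l=1}^M(1-\chi_l)+\sum_{I}\prod_{l\in I}\chi_l,$$
where $I$ runs over the subsets of $\{1,\dots,M\}$ with $M/2$ elements. Multiply by $S_n(\gamma)f(\gamma^{-1}x)$, sum over $\gamma$, and average over the $i_l$.

By \eqref{eqn:path} and Lemma \ref{lem:conv}, each factor $1-\chi_l$ yields
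$$\lesssim KR_{n_l}(A_Du)_{n-n_l}\lesssim K(A_Du)_n\lesssim K\A_n^Mf,$$
because $D\le w(n)\le5D$.

Now fix $I$ and let $r=\max I\ge2$. By \eqref{eqn:path}, its term is at most
$$C^r(T^*Q_1T^*Q_2\cdots T^*Q_ru)_n,$$
where $Q_l$ is multiplication by $1_{Z_k}$ for $l\in I$ and the identity otherwise. Apply Lemma \ref{lem:TT}(2) to the first $T^*$. Apply Lemma \ref{lem:TT}(3) to the factors $T^*Q_l$ with $l\in I\setminus\{1\}$, of which there are at least $M/4$. The remaining factors have bounded norm. So the supremum of this term over $n$ has $L^2$ norm at most
$$C^MK^{-M/8}D^{-1/2}\|1_{Z_k}u\|_2\le C^MK^{-M/8}(4M\epsilon_k)^{1/2}.$$
There are at most $2^M$ sets $I$, and $C$ does not depend on $K$ or $M$. The claim follows for a large constant $K$.

\medskip
The function $\cE=\sup_k\cE_k$ has the required properties.
\end{proof}

\subsection{The key estimate}

For $U,U'\ge0$ and $k\ge0$ let
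$$B_k(U,U')=\sum_t\ \sum_{2^k\le j<2^{k+1}}\ip{U_t}{S_jU'_{t+j}} .$$
This is the part of $\ip U{\cP U'}$ at scale $2^k$. The important feature of the next bound is that its main term does not involve $U'$.

\begin{prop}\label{prop:key}
Suppose that $g=\overline U\le1$ and $g'=\overline{U'}\le1$. If $k$ runs over a set of at most $J$ nonnegative integers, then
$$\sum_kB_k(U,U')\lesssim J\|g\|_1+J^{3/4}\|g'\|_1 .$$
\end{prop}

\begin{proof}
For a given $k$, write $D=2^{k+1}$ and $W=W_{3D}$.

\medskip\noindent{\bf Claim 1}. For all such $U,U'$ and all $K\ge1$,
$$B_k(U,U')\lesssim K\ip g{Wg'}+K^{-1/2}\ip g{Wg}^{1/2}\|g'\|_2 .$$

\noindent{\em Proof of Claim 1.} By \eqref{eqn:path}, $S_j\lesssim R_iR_{i'}R_{i''}$ whenever $i+i'+i''=j$. For $2^k\le j<2^{k+1}$ there are $\asymp D^2$ such triples, so $B_k(U,U')\lesssim D\ip U{T^3U'}$. Let $V=TU'$ and $Z=\{V>KA_DV\}$. Since $\overline V=W_Dg'$, we have $V\le KD^{-1}W_Dg'+1_ZV$. Therefore
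$$B_k(U,U')\lesssim K\ip g{W_D^3g'}+D\|T^*U\|_2\|T(1_ZV)\|_2 .$$
By Lemma \ref{lem:conv}, $W_D^3\lesssim W$. Lemma \ref{lem:TT}(1),(3) bounds the second term as claimed.

\medskip
Let $0<\eta\le1$. Put $\rho_k=2\eta+6K_0W_{9D}g$ and
$$\omega_k=\sum_\gamma W(\gamma)\,m\{x:Wg(x)>\rho_k(\gamma^{-1}x)\}.$$

\noindent{\bf Claim 2}. $\sum_{k\ge0}\omega_k\lesssim\eta^{-2}\|g\|_1$.

\noindent{\em Proof of Claim 2.} We have $W=\sum_jc_jS_j$ with $\sum_jc_j\lesssim1$ and $\sum_{j\ge6D}c_j\lesssim1/D$. The terms with $j\ge6D$ contribute $\lesssim D^{-1}m\{Wg>\eta\}\lesssim D^{-1}\eta^{-1}\|g\|_1$ to $\omega_k$. This is summable in $k$.

Let $j<6D$ and $0\le t<3D$, and let $s$ range over $\eta,2\eta,4\eta,\dots$. Since $R_tg\lesssim1$, considering the $s$ with $s<R_tg(x)\le2s$ shows that for all $x,y$,
$$R_tg(x)\le\eta+2K_0R_{t+j}g(y)+C\sum_s1\{R_tg(x)>s,\ R_{t+j}g(y)\le s/K_0\}.$$
Average over $t$. If $Wg(x)>\rho_k(y)$, then the average of the last term exceeds $\eta$. So the terms with $j<6D$ contribute
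$$\lesssim\eta^{-1}\sum_s\int_0^1\max_{j<6D}\Delta^g_s\big(\lfloor3\lambda D\rfloor,\lfloor3\lambda D\rfloor+j\big)\,d\lambda$$
to $\omega_k$. For fixed $\lambda$, the intervals $[\lfloor3\lambda D\rfloor,9D)$ are disjoint as $k$ runs over a class modulo $\lceil\log_2(3/\lambda)\rceil$. By Proposition \ref{prop:cross}, the sum of the integrands over $k$ is $\lesssim\log(3/\lambda)\|g\|_1/s$. Integrating over $\lambda$ and summing over $s$ proves the claim.

\medskip
Fix $k$ and partition $X$ in two ways:
\begin{gather*}
X_0=\{Wg\le\eta\},\qquad X_i=\{2^{i-1}\eta<Wg\le2^i\eta\}\quad(i\ge1),\\
Y_l=\{2^l\eta\le\rho_k<2^{l+1}\eta\}\quad(l\ge1).
\end{gather*}
Let $g_i=g1_{X_i}$, $g_l'=g'1_{Y_l}$, $\alpha_i=\|g_i\|_1$ and $\alpha_l'=2^l\eta\|g_l'\|_1$. Then
$$\sum_i\alpha_i=\|g\|_1,\qquad\sum_l\alpha'_l\le\int\rho_kg'\,dm\lesssim\eta\|g'\|_1+\|g\|_1 .$$
Also $\ip{g_i}{Wg_i}\le2^i\eta\alpha_i$ and $\|g'_l\|_2^2\le\|g'_l\|_1$. So Claim 1 gives
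$$B_k(1_{X_i}U,1_{Y_l}U')\lesssim K\ip{g_i}{Wg_l'}+K^{-1/2}2^{(i-l)/2}(\alpha_i\alpha_l')^{1/2}.$$
For $i\le l+1$ take $K=1$. For $i\ge l+2$ take $K=4^{i-l}$, which is $\lesssim\eta^{-2}$ if $X_i$ is nonempty. In this second case $Wg(x)>\rho_k(y)$ for all $x\in X_i$ and $y\in Y_l$. Summing over $i$ and $l$, we get
\begin{align*}
B_k(U,U')&\lesssim\ip g{Wg'}+\eta^{-2}\omega_k+\sum_{i,l}2^{-|i-l|/2}(\alpha_i+\alpha_l')\\
&\lesssim\|g\|_1+\eta\|g'\|_1+\eta^{-2}\omega_k .
\end{align*}
By Claim 2, the sum over $k$ is $\lesssim(J+\eta^{-4})\|g\|_1+J\eta\|g'\|_1$. Take $\eta=J^{-1/4}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:linear}}

Let $c=3+2a_1$ and assume $M\ge2c$. For $\lambda\in\{1,c\}$ define
$$U^\lambda(y,t)=\frac{1}{w(\tau(y))}\,1\{|t-\tau(y)|\le\lambda w(\tau(y))\}\qquad(y\in E),$$
and let $U^\lambda(y,t)=0$ for $y\notin E$. For $x\in E$ put $V(x)=\cP U^c(x,\tau(x))$. This is a bounded function.

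\medskip\noindent{\bf Claim}. For every measurable $F\subset E$, $\int_FV\,dm\le CJm(F)+CJ^{3/4}m(E)$.

\noindent{\em Proof of Claim.} Write $n=\tau(x)$ and $n'=\tau(\gamma^{-1}x)$. Then $V(x)$ is the sum of $S_j(\gamma)/w(n')$ over the pairs $(j,\gamma)$ with $\gamma^{-1}x\in E$ and $|n+j-n'|\le cw(n')$. For these pairs, $n\le2n'+c$ and $w(n)\le2w(n')$. We divide them into three groups.

The terms with $j<w(n)$ add up to $O(1)$ at each $x$.

The terms with $n\le w(n')$ have $|j-n'|\le(c+1)w(n')$. After the substitution $y=\gamma^{-1}x$ they add up to $O(1)$ at each $y\in E$. So their integral is $\lesssim m(E)$.

The remaining terms have $n,j\ge1$, $n'<nM$ and $n/M<j<2nM$. For $l\ge0$ let
$$F_l=\{x\in F:M^l\le\tau(x)<M^{l+1}\},\qquad E_l=\{y\in E:M^l\le2\tau(y)+c,\ \tau(y)<M^{l+2}\}.$$
If $x\in F_l$, then $\gamma^{-1}x\in E_l$ and $j$ lies in one of at most $4J$ dyadic intervals determined by $l$. Apply Proposition \ref{prop:key} to $1_{F_l}(x)1_{\{t=\tau(x)\}}$ and $1_{E_l}U^c/(2c+1)$. It shows that the integral of these terms over $F_l$ is $\lesssim Jm(F_l)+J^{3/4}m(E_l)$. No point lies in more than three of the sets $E_l$, so the claim follows.

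\medskip
Take $F=\{V>2CJ\}$, with $C$ as in the claim. Then $m(F)\le J^{-1/4}m(E)$. Put $U=1_{E\setminus F}U^1$. We check that it satisfies the hypothesis of Proposition \ref{prop:principle} with $A=2CJ$.

Let $x\in E\setminus F$, $n=\tau(x)$ and $|t'-n|\le w(n)+a_1$. Suppose that $j,n'\ge0$ and $|t'+j-n'|\le w(n')$. Then $n-n'\le w(n)+w(n')+a_1$. Dividing by $M\ge4$ gives $w(n)\le(2+a_1)w(n')$, and therefore $|n+j-n'|\le cw(n')$. This shows that $\cP U(x,t')\le V(x)\le2CJ$.

So $\cP U\lesssim J$ everywhere. By the definition of $R_t$ and the symmetry of $S_j$,
$$\int_{E\setminus F}\A^M_{\tau}f\,dm=\sum_{t\ge0}\ip{U_t}{R_tf}\le\sum_{i\in\ZZ}\phi(i)\ip{(\cP U)_i}{f}\lesssim J\|f\|_1 .$$
This completes the proofs of Proposition \ref{prop:linear} and Theorem \ref{thm:max}. \qed

\section{Divergence beyond $\LLL$}\label{sec:div}

We build the example on a finite set and then transfer it to the group.

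\subsection{A finite model}

\begin{lem}\label{lem:chain}
There are absolute constants $c_0,C_0>0$ with the following property. For each integer $J\ge2$ there are an irreducible reversible continuous-time Markov chain on a finite probability space $(V,\mu)$, with transition operators $P_t$, and a function $f\ge0$ on $V$, such that
$$\|f\|_1\le1,\qquad\|f\|_\infty\le\exp\exp(C_0J),\qquad\mu\Big\{\sup_{t>0}P_tf>c_0J\Big\}\ge1/4 .$$
\end{lem}

\begin{proof}
Let $Q=\{0,1\}^J$, $t_0=4^{J+1}$ and $L=8t_0^2$. For $x\in Q$ put $\tau(x)=t_0+\sum_{k=1}^J4^kx_k\in[t_0,2t_0]$. Let $V=Q\times\{0,\dots,L\}$, with $\mu(x,i)$ proportional to $L^{-i}$. Thus $Q\times\{0\}$ has mass at least $1/2$.

For $1\le i\le L$, the chain jumps down from $(x,i)$ to $(x,i-1)$ at rate $L/\tau(x)$, and back up at rate $1/\tau(x)$. On $Q\times\{0\}$, the $k$-th coordinate also flips at rate $4^{-k}/2$. This chain is irreducible and reversible. Let $f=L^L1_{Q\times\{L\}}$. Both norm bounds hold. By reversibility, the transition probabilities $p_t$ satisfy
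$$P_tf(y,0)=\sum_{x\in Q}p_t\big((x,L),(y,0)\big).$$

Take $t=\tau(y)$. Upward jumps have rate at most $1/t_0$, so $p_t$ is at least $e^{-2}$ times the transition probability of the chain with these jumps deleted. In that chain the descent time from $(x,L)$ to $(x,0)$ has mean $\tau(x)$ and variance $\tau(x)^2/L\le1/2$. So it is within $1$ of $\tau(x)$ with probability at least $1/2$.

Suppose $y_k=1$, and consider the $2^{k-1}$ points $x$ with $x_k=0$ and $x_l=y_l$ for $l>k$. After such a descent, the remaining time $s$ lies in $[\frac234^k,\frac434^k]$. The probability of moving from $x$ to $y$ in this time is at least
$$\prod_{l\le k}\tfrac12\big(1-e^{-s4^{-l}}\big)\prod_{l>k}e^{-s4^{-l}}\gtrsim2^{-k}.$$
Different values of $k$ use different points $x$. Hence $P_{\tau(y)}f(y,0)\gtrsim\sum_ky_k$, and this sum is at least $J/2$ for at least half of all $y$.
\end{proof}

\subsection{The drift in a free quotient}

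Let $\pi:\Gamma\to\FF_2$ be a surjective homomorphism, and let $\psi(\gamma)$ be the word length of $\pi(\gamma)$. Then $\psi$ is symmetric and subadditive, and $\psi(\gamma)\lesssim1+|\gamma|$. Let $\widehat S_n$ denote $S_n$ normalized to have mass one.

\begin{lem}\label{lem:drift}
There is $\ell\ge0$ such that $\widehat S_n\{|\psi/n-\ell|>\epsilon\}\to0$ for every $\epsilon>0$. If the exponential growth rate of $\ker\pi$ with respect to $d$ is less than $v$, then $\ell>0$.
\end{lem}

\begin{proof}
We follow Steele's proof of the subadditive ergodic theorem \cite{St89}. Let $p_n(\xi)$ be a Borel choice of the ancestor $e^{(n)}$, with $p_0=e$. Put $\psi_n(\xi)=\psi(p_n(\xi))$ and $\xi_n=p_n(\xi)^{-1}\xi$. Every $q$ with $|q|=n+O(1)$ and $h_\xi(q)=-n+O(1)$ is within $O(1)$ of $p_n(\xi)$. Together with \eqref{eqn:cocycle}, this has two consequences. First, for some constant $C_1$,
$$\psi_{i+j}(\xi)\le\psi_i(\xi)+\psi_j(\xi_i)+C_1.$$
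Second, $d(\gamma p_n(\xi),p_n(\gamma\xi))$ is bounded in $n$. So $\liminf_n\psi_n/n$ is $\Gamma$-invariant, and equals a constant $\ell$ almost everywhere.

By \eqref{eqn:qc}, $\nu\{p_i=\gamma,\ \xi_i\in Y\}\lesssim e^{-vi}\nu(Y)$ for Borel $Y$. Summing over $\gamma$ gives $\nu\{\xi_i\in Y\}\lesssim\nu(Y)$. Given $\epsilon>0$, choose $N$ so large that
$$Y=\{\xi:\psi_j(\xi)+C_1>(\ell+\epsilon)j\text{ for all }1\le j\le N\}$$
has measure less than $\epsilon$. Starting from $i=0$, advance by $1$ if $\xi_i\in Y$, and otherwise by some $j\le N$ with $\psi_j(\xi_i)+C_1\le(\ell+\epsilon)j$. This gives
$$\psi_n(\xi)\le(\ell+\epsilon)n+C\,\#\{i<n:\xi_i\in Y\}+CN .$$
Hence $\int(\psi_n/n-\ell)_+\,d\nu\to0$. By the definition of $\ell$, it follows that $\psi_n/n\to\ell$ in measure.

For $\gamma\in\Sigma_n$, the set $\gamma\{\eta:|\gamma|-h_\eta(\gamma^{-1})\le2a_0\}$ has measure $\gtrsim e^{-vn}$, and on it $d(p_n(\xi),\gamma)=O(1)$. So $\widehat S_n(A)\lesssim\nu\{\xi:d(p_n(\xi),A)\le C\}$ for every $A\subset\Gamma$. This proves the first assertion.

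Suppose $\ell=0$. For every $\epsilon>0$ and all large $n$, there are $\gtrsim3^{-\epsilon n}e^{vn}$ elements of $\Sigma_n$ with a common image of length at most $\epsilon n$. This image has a lift of length at most $C\epsilon n$. Multiplying by the inverse of the lift gives as many elements of $\ker\pi$, of length at most $(1+C\epsilon)n+a$. So $\ker\pi$ has growth rate $v$.
\end{proof}

\begin{prop}\label{prop:div}
If $\ell>0$ and \eqref{eqn:cond} fails, then $\{\beta_r\}$ diverges in $\Phi(L)$.
\end{prop}

\begin{proof}
Fix $J$, take $V,\mu,P_t,f$ from Lemma \ref{lem:chain}, and let $\kappa>0$. Give $V^{\FF_2}$ the law of the Markov chain indexed by the Cayley tree, with marginal $\mu$ and transition operator $P_\kappa$ on each edge. This law is shift-invariant by reversibility. It is mixing because $P_t$ converges to equilibrium. Let $\Gamma$ act through $\pi$, and put $\tilde f(z)=f(z_e)$, so that $\tilde f(\gamma^{-1}z)=f(z_{\pi(\gamma)})$.

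Fix $y\in V$ and $t>0$. Put $n=\lfloor t/(\ell\kappa)\rfloor$ and let $\kappa\to0$. Conditionally on $z_e=y$, the mean of $\widehat S_n\tilde f$ is $\sum_\gamma\widehat S_n(\gamma)P_{\kappa\psi(\gamma)}f(y)$, which tends to $P_tf(y)$ by Lemma \ref{lem:drift}. The second moment is
$$\sum_{\gamma,\gamma'}\widehat S_n(\gamma)\widehat S_n(\gamma')\,P_{\kappa j}\big(P_{\kappa(\psi(\gamma)-j)}f\cdot P_{\kappa(\psi(\gamma')-j)}f\big)(y),$$
where $2j=\psi(\gamma)+\psi(\gamma')-\psi(\gamma^{-1}\gamma')$. By Lemma \ref{lem:conv}, the law of $\gamma^{-1}\gamma'$ is $\lesssim R_{2n}$. So Lemma \ref{lem:drift} gives $\kappa j\to0$ in probability, and the second moment tends to $(P_tf(y))^2$. Since $V$ is finite, we conclude that for small $\kappa$,
$$\sup_n\widehat S_n\tilde f>c_0J\quad\text{on a set of measure at least }1/8.$$
Recall also that $\widehat S_n\lesssim\beta_{n+a}$.

We now take a product, as in \cite{Ta15}. Since \eqref{eqn:cond} fails, we can choose $H_i$ with $\Phi(H_i)\le4^{-i}H_i\log\log H_i$ and with $J_i=\lfloor C_0^{-1}\log\log H_i\rfloor\ge2^i$. In the action just constructed for $J_i$, put $f_i=2^i\tilde f/J_i$. Then $f_i\le H_i$, so by convexity
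$$\int\Phi(f_i)\le\|f_i\|_1\frac{\Phi(H_i)}{H_i}\lesssim2^{-i}.$$
Moreover $\sup_r\beta_rf_i\gtrsim2^i$ with probability at least $1/8$. The product of these actions is mixing for $\FF_2$, hence ergodic for $\Gamma$. On the product, $\sup_if_i$ belongs to $\Phi(L)$. By independence and the Borel--Cantelli lemma, its maximal function is infinite almost everywhere.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:div}, \ref{thm:free} and \ref{thm:Lie}}

We need to pass from a subgroup to the ambient group. Let $G$ be a hyperbolic group and $\Lambda$ a subgroup of finite index, or let $G$ be a rank-one simple Lie group and $\Lambda$ a torsion-free uniform lattice. With the restricted metric, or the orbit metric from $G/K$, $\Lambda$ is a hyperbolic group. Balls in $G$ and in $\Lambda$ of radius $r\ge1$ both have volume $\asymp e^{vr}$.

\begin{lem}\label{lem:induce}
If the ball averages of $\Lambda$ satisfy the weak $\LLL$ maximal inequality, then so do those of $G$. If the ball averages of $\Lambda$ diverge in $\Phi(L)$, then so do those of $G$.
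\end{lem}

\begin{proof}
Let $\Omega$ be a bounded fundamental domain for $G/\Lambda$, and normalize its Haar measure to be $1$. In an action of $G$, put $\bar f(x)=\int_\Omega|f(gx)|\,dg$. Since $G=\Lambda\Omega^{-1}$, we have $\beta^G_r|f|\lesssim\beta^\Lambda_{r+C}\bar f$. Jensen's inequality now gives the first statement.

Given an ergodic action of $\Lambda$ on $X$, the induced action of $G$ on $(G\times X)/\Lambda$ is ergodic. For $0\le f\in\Phi(L)$ define $f'[g,x]=f(x)$ for $g\in\Omega$, so that $f'\in\Phi(L)$. For $g_0,g\in\Omega$ and $\gamma\in\Lambda$, the element $(g_0\gamma g^{-1})^{-1}$ sends $[g_0,x]$ to $[g,\gamma^{-1}x]$. Hence $\beta^G_{r+C}f'[g_0,x]\gtrsim\beta_r^\Lambda f(x)$, which gives the second statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:div}]
Let $\Lambda<\Gamma$ have finite index and let $\pi:\Lambda\to\FF_2$ be onto. Then $\ker\pi$ is not co-amenable in $\Gamma$. Coulon, Dal'Bo and Sambusetti \cite[Theorem 1.1]{CDS18} proved the following: if a hyperbolic group acts on one of its Cayley graphs, or properly and cocompactly on a $CAT(-1)$ space, then a subgroup has the full exponential growth rate if and only if it is co-amenable. So $\ker\pi$ has growth rate less than $v$. Apply Lemma \ref{lem:drift} and Proposition \ref{prop:div} to $\Lambda$, and then Lemma \ref{lem:induce}.
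\end{proof}

If $f\in\LLL$ and $\lambda>0$, then $\int\Phi_0(|f|1_{\{|f|>H\}}/\lambda)\,dm\to0$ as $H\to\infty$. So the weak maximal inequality extends pointwise convergence from bounded functions to $\LLL$. The identification of the limit extends too, by continuity in $L^1$.

\begin{proof}[Proof of Theorem \ref{thm:free}]
If \eqref{eqn:cond} holds then $\Phi(L)\subset\LLL$. For bounded $f$, $\sigma_{2n}f$ converges a.e.\ by \cite{NS94}. Since $\sigma_n\lesssim\beta_n$, Theorem \ref{thm:max} gives convergence in $\LLL$.

If \eqref{eqn:cond} fails, Theorem \ref{thm:div} gives $0\le f\in\Phi(L)$ with $\sup_n\sigma_nf=\infty$ a.e. By convexity, $f'=\frac12(f+\sigma_1f)$ lies in $\Phi(L)$. Since $\sigma_{2n}\sigma_1\ge\frac12\sigma_{2n+1}$, we have $\sigma_{2n}f'\ge\frac14(\sigma_{2n}f+\sigma_{2n+1}f)$. This sequence is unbounded a.e.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lie}]
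Balls are invariant under the finite center. After averaging $f$ over the center, we may therefore assume that it is trivial. Then $G$ has a torsion-free uniform lattice \cite{Bo63}. Theorem \ref{thm:max} and Lemma \ref{lem:induce} give the weak $\LLL$ maximal inequality for $G$. The pointwise ergodic theorem holds for bounded functions \cite{NS97,BN19}, and hence in $\LLL$.

For every $n\ge2$, the group $SO^0(n,1)$ has a torsion-free uniform lattice which is large. For $n=2$ take a surface group, and for general $n$ see Lubotzky \cite{Lu96}. If \eqref{eqn:cond} fails, Theorem \ref{thm:div} and Lemma \ref{lem:induce} show that $\{\beta_r\}$ diverges in $\Phi(L)$.
\end{proof}

\end{document}
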